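# The sharp threshold for congruence classes of triangles in $\mathbb F_p^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\equiv3\pmod4$ be prime. We prove that every $E\subset\mathbb F_p^2$ with $|E|\ge p^{3/2}$ determines a positive proportion of all congruence classes of triangles, and almost all of them if $|E|/p^{3/2}\to\infty$. This is optimal up to constants. The main tool is a Guth–Katz incidence theorem in characteristic $p$ with no restriction on the number of lines.

## 1. Introduction

For $E\subset\mathbb F_p^2$, let $T_j(E)$ be the set of classes of $j$-tuples in $E^j$ under $O_2(\mathbb F_p)\ltimes\mathbb F_p^2$. Triangles are the case $j=3$. The whole plane determines $\asymp p^{2j-3}$ classes. Implied constants are absolute, except that they may depend on $j$.

### Previous results

Let $p\equiv3\pmod 4$. Bennett, Iosevich and Pakianathan [BIP] proved that $|T_3(E)|\gg p^3$ when $|E|\ge Cp^{7/4}$. Bennett, Hart, Iosevich, Pakianathan and Rudnev [BHIPR] lowered the exponent to $8/5$ and showed that it cannot be below $3/2$. Pham [P] obtained the exponent $2-\frac{2}{2j-1}$ for $j$-tuples. These are the best thresholds I know of, and they are the ones recorded in the 2026 paper [PQSTX], which treats small sets. In the real plane, Rudnev [R] deduced the sharp bound for triangles from the Guth–Katz theorem [GK].

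Lewko [L] recently proved a Szemerédi–Trotter theorem in arbitrary fields; Miao and Xie [MX] independently proved the prime-field case. Pham, Shen, Tran and Xue [PSTX] then proved the Guth–Katz incidence bound for fewer than $p^2/6$ lines. A set of $N$ points gives rise to $N^2$ lines, so their theorem and Rudnev's argument handle $N\le p$. For larger $N$, sampling the lines loses a factor $N/p$ and does not improve $8/5$.

### New results

**Theorem 1.** Let $p\equiv3\pmod4$ be prime, $j\ge3$, and $E\subset\mathbb F_p^2$ with $N=|E|\ge p$. Then
$$|T_j(E)|\gg\min\{N^{j-1},p^{2j-3}\},\qquad 
1-\frac{|T_j(E)|}{|T_j(\mathbb F_p^2)|}\ll\frac{p^{2j-3}}{N^{j-1}}.$$

The first bound is sharp for every $N$. Indeed, an $N$-point subset of a square grid of side $\lceil\sqrt N\rceil$ has $|T_j(E)|\le|E-E|^{j-1}\le(9N)^{j-1}$. So the threshold has order exactly $p^{3/2}$ for triangles, and $p^{2-1/(j-1)}$ in general.

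For the other odd primes we lose a logarithm.

**Theorem 2.** If $p\equiv1\pmod4$ is prime and $N=|E|\ge p^{3/2}$, then $|T_3(E)|\gg\min\{N^2/\log p,\ p^3\}$.

Both results rest on the following theorem, whose new range is $L\ge p^2/6$. In characteristic zero we put $p=\infty$.

**Theorem 3.** Let $P$ be a set of $m$ points and $\mathcal L$ a set of at most $L$ lines in $K^3$, where $K$ is a field of characteristic $p$. If no plane contains more than $\sqrt L$ of the lines, then the number of incidences satisfies
$$I(P,\mathcal L)\ll m^{1/2}L^{3/4}+m+L+\frac{mL}{p^2}.$$

The last term is necessary, as $P=\mathbb F_p^3$ shows.

### Method and credit

We use polynomials in a point and a direction. This idea appears in [L] and in the "hidden derivatives" of [BCPZZ]. Two direction variables, radial vanishing conditions and Wronskians are also used in [PSTX].

The new ingredient is a descent on pairs of coprime equations. For $k$-rich points it needs only degrees of order $\sqrt{L/k}$, which can be less than $p$ even when $L$ is much larger than $p^2$. Lemma 9 adapts the method of Philippon's zero estimates [Ph]. Lemma 11 is a Castelnuovo-type genus bound, in the spirit of Kollár [K]. Section 6 follows the framework of [ES, BIP, BHIPR, R].

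Most of the paper proves the following statement.

**Proposition 4.** There is an absolute constant $C_0$ with the following property. Let $K$ be algebraically closed, let $P\subset K^3$ have $m\ge1$ points, let $r\ge1$ be an integer, and put $s=\lceil(m/r^3)^{1/2}\rceil$. Suppose $p\ge C_0rs$. Then every finite set of lines has a partition $\mathcal L'\cup\mathcal L''$ such that
$$I(P,\mathcal L')\le C_0(r|\mathcal L'|+s^2m)$$
and the lines of $\mathcal L''$ lie in at most $C_0rs^2$ planes.

## 2. Preliminaries

Fix $K,P,r,s$ as in Proposition 4. Choose coordinates $(t,x)\in K\times K^2$ so that each given line has the form $\ell=\{(t,u+tv)\}$ with $u,v\in K^2$. Its *lift* is
$$\hat\ell=\{(t,u+tv,v):t\in K\}\subset\mathbb A^5.$$
On $\mathbb A^5$, with coordinates $(t,x,v)$, put
$$X=\partial_t+v_1\partial_{x_1}+v_2\partial_{x_2}.$$
In the coordinates $(t,u,v)$, where $u=x-tv$, this is $\partial_t$. Thus $X$ differentiates along lifts. We will use the pairwise complementary subspaces
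$$U_\tau=\{(-\tau w,w):w\in K^2\}\qquad(\tau\in K)$$
of $(u,v)$-space. Zero sets are denoted by $Z(\cdot)$.

**Weights.** Give $t,x_1,x_2$ weight $1/r$ and $v_1,v_2$ weight $1$. Let $\|f\|$ be the weighted degree, and put $R_D=\{f:\|f\|\le D\}$. Then
$$\|fg\|=\|f\|+\|g\|,\qquad \|Xf\|\le\|f\|+1,\qquad \deg f\le r\|f\|.$$
For real $D>0$ and nonconstant $\varphi$,
$$\dim R_D\ge5^{-5}r^3D^5,\qquad 
\dim\frac{R_D}{R_D\cap(\varphi)}\ge5^{-5}r^3D^4\min\{\|\varphi\|,D\}.\tag{1}$$
For the first bound, count the monomials in which each variable contributes weight at most $D/5$. For the second, use a monomial order refining weight. Some variable contributes weight at least $\|\varphi\|/5$ to the leading monomial of $\varphi$. Keep only the monomials in which that variable has a smaller exponent. These are independent modulo $\varphi$.

**Degrees.** We measure degrees of subvarieties of $\mathbb A^5$ by taking closures in $\mathbb P^3\times\mathbb P^2$, embedded by $\mathcal O(r,1)$. The whole space has degree $10r^3$. A hypersurface of bidegree $(\alpha,\beta)$ has degree $6\alpha r^2+4\beta r^3$, so
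$$\deg Z(\varphi)\le10r^3\|\varphi\|.$$
For an integer $d\ge1$, the elements of $R_d$ come from forms of degree $d$ in this embedding. Let $H_S(d)$ be the dimension of the restriction of $R_d$ to a set $S$. We use two standard facts, valid in every characteristic.

*Bézout's inequality* [F, §12.3]. If $V$ is smooth, locally closed and equidimensional, and $h_1,\dots,h_c\in R_d$, then
$$\sum_W\deg W\cdot\operatorname{length}\bigl(\mathcal O_{V,W}/(h_1,\dots,h_c)\bigr)\le d^c\deg V.\tag{2}$$
The sum is over the components $W$ of $V\cap Z(h_1,\dots,h_c)$ of codimension $c$ in $V$.

*A Hilbert function bound.* If $W$ is irreducible of dimension $e\le4$, then
$$H_W(d)\le d^e\deg W+e\le5d^e\deg W.\tag{3}$$
This is the inequality "degree $\ge$ codimension $+1$" for the $d$-th Veronese image of $W$ in its linear span.

## 3. Two coprime equations

**Lemma 5.** Let $f$ be squarefree and vanish on a family of lifts. Suppose that for each irreducible factor $\varphi$ of $f$ there is $G_\varphi\in R_D\setminus(\varphi)$ vanishing on those lifts of the family that lie in $Z(\varphi)$ and along which $df\not\equiv0$. Then some $g\in R_{D+\|f\|}$ coprime to $f$ vanishes on the whole family.

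*Proof.* An irreducible $\varphi$ is not a $p$-th power, so it has a nonzero partial derivative $\varphi'$. Put
$$g=\sum_\varphi G_\varphi\,\varphi'\,f/\varphi.$$
Modulo each $\varphi$ exactly one term is nonzero, so $g$ is coprime to $f$. On a lift in $Z(\varphi)$, the polynomial $g$ equals $G_\varphi$ times a partial derivative of $f$, and so vanishes. ∎

**Lemma 6.** Let $A$ be a sufficiently large absolute integer, let $D=As$, and suppose $p>rD$. There are coprime $f,g\in R_{2D+1}$, with $f$ squarefree, vanishing on the lift of every line with more than $Ar+1$ points of $P$.

*Proof.* Require of $Q\in R_D$ that $(X^iQ)(z,\cdot)$ be the zero polynomial in $v$ for all $z\in P$ and $0\le i<s$. These polynomials have degree less than $2D$. Since $m\le r^3s^2$, there are at most $4msD^2\le4A^{-3}r^3D^5$ linear conditions. By (1) there is a solution $Q\ne0$.

On a lift, $Q$ has degree at most $Ars$ in $t$, and it vanishes to order at least $s$ above each point of $P$. So it vanishes on all the lifts in question. Let $f$ be its squarefree part. By Lemma 5, it suffices to find a suitable $G_\varphi\in R_{D+1}$ for each irreducible factor $\varphi$.

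If $X\varphi\ne0$, take $G_\varphi=X\varphi$. It vanishes on all lifts in $Z(\varphi)$. It is not divisible by $\varphi$, since its degree in $(t,x)$ is smaller.

Suppose $X\varphi=0$. Since $rD<p$, we have $\varphi=F(u,v)$ for a polynomial $F$. In the coordinates $(t,x,v)$, the polynomial $\varphi$ must involve $v$, as otherwise all its partial derivatives would vanish. Thus $1\le\|\varphi\|\le D$.

Call $z=(\tau,x)$ *special* if $\varphi(z,\cdot)\equiv0$, that is, $F(x-\tau v,v)\equiv0$. In that case $dF$ annihilates $U_\tau$ at the parameters of every line through $z$. If a line has two special points, then $d\varphi$, and hence $df$, vanishes along its lift. So we need only consider lines with at most one special point.

Require of $G\in R_D$ that $\varphi(z,\cdot)$ divide $(X^iG)(z,\cdot)$ for all nonspecial $z\in P$ and $0\le i<s$. Bivariate polynomials of degree less than $2D$ span a space of dimension at most $2De$ modulo a nonzero polynomial of degree $e$. The number of conditions is therefore at most
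$$2msD\|\varphi\|\le2A^{-3}r^3D^4\|\varphi\|.$$
By (1) there is a solution $G_\varphi\notin(\varphi)$. On a lift in $Z(\varphi)$, it vanishes to order at least $s$ above each nonspecial point of $P$. It vanishes identically if there are more than $Ar$ such points. ∎

## 4. Systems of equations

A *system* is a tuple of polynomials $\Phi=(f_1,\dots,f_q)$ with $0\le q\le3$. Let $V_\Phi$ be the set of common zeros at which $df_1,\dots,df_q$ are independent. It is smooth of pure dimension $5-q$, so its irreducible components are disjoint.

We say that $\Phi$ *carries* $\ell$ if $V_\Phi$ contains all but finitely many points of $\hat\ell$. These points lie in a single component, denoted $V_{\Phi,\ell}$.

For $q=2$, put $\Delta=\det(\partial f_i/\partial v_k)$, computed in the coordinates $(t,x,v)$. We say that $\Phi$ *controls* $\ell$ if it carries $\ell$ and either $q=3$, or $q=2$ and $\Delta\not\equiv0$ on $\hat\ell$.

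Throughout this section $d\ge1$ is an integer and $f_1,\dots,f_q\in R_d$.

**Lemma 7.** If $p>rd+3$ and $\Phi$ controls every line of $\mathcal L$, then $I(P,\mathcal L)\ll r|\mathcal L|+d^2m$.

*Proof.* Put $F_i(t,u,v)=f_i(t,u+tv,v)$ and fix $\ell\in\mathcal L$. For $n\in K^4$, let $\Lambda_i(n)\in K[t]$ be the derivative of $F_i$ in the $(u,v)$-direction $n$, evaluated at the parameters of $\ell$. It has degree at most $rd$. Put $T=\bigcap_i\ker\Lambda_i$.

First, $T\cap U_\tau=0$ for all but at most two values of $\tau$. To see this, note that $\partial_tF_i=0$ on $\hat\ell$. So the differentials $df_i$ at the point $t=\tau_0$ of $\hat\ell$ are the forms $n\mapsto\Lambda_i(n)(\tau_0)$.

- If $q=3$, these forms are independent for some $\tau_0$. Then $\dim T\le1$, and $T$ meets at most one $U_\tau$ nontrivially.
- If $q=2$, choose $\tau_0$ where $\Delta\ne0$. The determinant of the two forms on $U_\tau$ is a polynomial in $\tau$ of degree at most two, and it is nonzero at $\tau_0$.

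Second, for each $i$ there are at most $4r$ values of $\tau$ at which a nonzero element of $\operatorname{im}\Lambda_i$ vanishes to order at least $d+3$. This space has dimension at most four and has a basis with distinct degrees less than $p$. Its Wronskian is nonzero by the Vandermonde formula, and has degree at most $4rd$. The Wronskian vanishes to order at least $d$ at each such $\tau$, which gives the bound.

Discard the incidences of $\ell$ at all these values of $\tau$. There are at most $12r+2$ of them.

Now fix $z=(\tau,x)\in P$ and consider the equations in $v$
$$(X^kf_i)(\tau,x,v)=0\qquad(1\le i\le q,\quad 0\le k\le d+2).\tag{4}$$
They have degree at most $2d+2$. If the incidence $(z,\ell)$ was kept, the direction of $\ell$ is a solution. Let $w$ be in the kernel of the Jacobian of (4) there, and put $n=(-\tau w,w)$. Since
$$(X^kf_i)(\tau,x,v)=(\partial_t^kF_i)(\tau,x-\tau v,v),$$
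each $\Lambda_i(n)$ vanishes to order at least $d+3$ at $\tau$. Hence each $\Lambda_i(n)$ is zero, and $n\in T\cap U_\tau=0$.

So the direction of $\ell$ is an isolated solution of (4). By Bézout's theorem there are at most $(2d+2)^2$ isolated solutions. ∎

**Lemma 8.** Let $q=2$ and $p>\max\{rd,2\}$. The lines $\ell$ carried by $\Phi$ for which $Xf_1$, $Xf_2$ and $\Delta$ all vanish identically on $V_{\Phi,\ell}$ lie in $O(rd^2)$ planes.

*Proof.* Let $V$ be such a component. Then $X$ is tangent to $V$, so it is a derivation of the function field $K(V)$. Since $\Delta=0$, after possibly exchanging the indices $1,2$ there is also a tangent field
$$Y=\partial_{v_1}+\omega\partial_{v_2},\qquad\omega\in K(V).$$
Their commutator is
$$Y'=[Y,X]=\partial_{x_1}+\omega\partial_{x_2}-(X\omega)\partial_{v_2}.$$
The fields $X,Y,Y'$ are independent, so they form a basis of the $K$-derivations of $K(V)$.

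Put $\eta=v_2-\omega v_1$. The identity $\delta x_2=\omega\,\delta x_1+\eta\,\delta t$ holds for $\delta=X,Y,Y'$, and hence for every derivation $\delta$. Taking $\delta=[Y,Y']$ gives $Y\omega=0$. Taking $\delta=[X,Y']$ gives $2X\omega=0$. Thus $X$ and $Y$ annihilate both $\omega$ and $\eta$, and therefore so does every derivation.

Consequently the three tangent fields
$$Y=\partial_{v_1}+\omega\partial_{v_2},\qquad Y'=\partial_{x_1}+\omega\partial_{x_2},\qquad X-v_1Y'=\partial_t+\eta\partial_{x_2}$$
have coefficients annihilated by all derivations. Apply them repeatedly to the identities $f_i=0$ in $K(V)$, and evaluate at a general point of $V$. This shows that all iterated derivatives of $f_i$ in the three corresponding constant directions vanish at that point.

Since $\deg f_i<p$, both $f_i$ vanish on the affine 3-space through the point with these directions. This space must be the closure of $V$. It has the form
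$$x_2=\omega_0x_1+\eta_0t+\zeta_0,\qquad v_2=\omega_0v_1+\eta_0.$$
It projects to a plane in $K^3$ and has degree $3r^2$. Since $\deg V_\Phi\le10r^3d^2$, there are $O(rd^2)$ such components. ∎

The next lemma extends a system by one equation, outside a set with small Hilbert function.

**Lemma 9.** For every $\varepsilon>0$ there is an integer $M$ such that the following holds when $p>M$. Let $q\le2$ and $h\in R_d$. There are at most $M$ polynomials $h'\in R_{Md}$ and a set $S\subset V_\Phi$ with these properties.

(a) Suppose $\Phi$ carries $\ell$, and $h$ vanishes on $\hat\ell$ but not identically on $V_{\Phi,\ell}$. Then either some $(\Phi,h')$ carries $\ell$, or $S$ contains all but finitely many points of $\hat\ell$.

(b) $H_S(d)\le\varepsilon r^3d^5$.

(c) If $q\ge1$, then $H_{S\cap Z(\varphi)}(d)\le\varepsilon r^3d^4\|\varphi\|$ for every irreducible factor $\varphi$ of $f_1$.

*Proof.* Let $V$ be the union of the components of $V_\Phi$ on which $h\not\equiv0$. For each set $J$ of $q+1$ coordinates, define
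$$D_J\psi=\det\frac{\partial(f_1,\dots,f_q,\psi)}{\partial J}.$$
These vector fields, at most ten in number, are tangent to $V$ and span each of its tangent spaces. They raise weighted degree by at most $2d$.

By a *derivative of length $k$* we mean $D_{J_1}\cdots D_{J_k}h$. Let $S_n$ be the set of points of $V$ where $h|_V$ vanishes to order at least $n$. Each $D_J$ lowers the order of a function at a point by at most one. If that order is positive and less than $p$, some $D_J$ lowers it by exactly one. So for $n<p$, the set $S_n$ is cut out in $V$ by the derivatives of length less than $n$. These lie in $R_{2nd}$.

Put
$$B=\lceil1250/\varepsilon\rceil,\qquad n_0=1,\qquad n_{i+1}=n_i+B(2n_i)^5.$$
Take $S=S_{n_5}$ and $M=10^{n_5}$. Let $h'$ range over the derivatives of length less than $n_5$.

For (a), let $n\ge1$ be the least order of $h|_V$ at a point of $\hat\ell\cap V$. If $n\ge n_5$, then $\hat\ell\cap V\subset S$. Otherwise some derivative $h'$ of length $n-1$ vanishes on $\hat\ell$ and has order exactly one on $V$ at some point of $\hat\ell\cap V$. Then $(\Phi,h')$ carries $\ell$.

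For (b), let $z\in S$. The six local dimensions $\dim_zS_{n_i}$, for $0\le i\le5$, are nonincreasing and lie in $\{0,\dots,4\}$. Two consecutive ones are equal. So for some $i\le4$, the point $z$ lies on a component $W$ of $S_{n_i}$ that is contained in $S_{n_{i+1}}$.

Fix $i$ and the codimension $c\in\{1,\dots,5-q\}$ of $W$ in $V$. Take $c$ general linear combinations $h_1,\dots,h_c$ of the derivatives of length less than $n_i$. Outside $S_{n_i}$, their common zero set has codimension at least $c$. Thus every such $W$ is a component of $V\cap Z(h_1,\dots,h_c)$.

Each $h_k$ vanishes on $V$ to order at least $n_{i+1}-n_i$ at every point of $W$. It therefore lies in that power of the maximal ideal of $\mathcal O_{V,W}$. So the length in (2) is at least $n_{i+1}-n_i$, and the total degree of these components is at most
$$\frac{(2n_id)^c\deg V}{n_{i+1}-n_i}\le\frac{d^c\deg V}{B}.$$
Apply (3) and sum over the at most 25 pairs $(i,c)$ to get
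$$H_S(d)\le125B^{-1}d^{5-q}\deg V.$$
Since $\deg V\le10r^3d^q$, this proves (b).

For (c), recall that $df_1\ne0$ on $V$. So $V\cap Z(\varphi)$ is a union of components of $V$, and its degree is at most $10r^3\|\varphi\|d^{q-1}$. Apply the same argument to this union. ∎

## 5. Proof of the incidence theorem

**Lemma 10.** Let $d\ge1$ be an integer and $p\ge Crd$, where $C$ is a large absolute constant. Let $f,g\in R_d$ be coprime, with $f$ squarefree, and suppose that both vanish on the lifts of $\mathcal L$. Then there is a partition $\mathcal L=\mathcal L_1\cup\mathcal L_2\cup\mathcal L_3$ such that:

1. $I(P,\mathcal L_1)\ll r|\mathcal L_1|+d^2m$.
2. The lines of $\mathcal L_2$ lie in $O(rd^2)$ planes.
3. There are a nonzero $f^*\in R_{d/8}$ and a $g^*\in R_{d/8+\|f\|}$ coprime to $f$, both vanishing on the lifts of $\mathcal L_3$.

*Proof.* We assign systems to lines in three stages. Whenever Lemma 9(a) gives its second alternative, we put the line in $\mathcal L_3$ and stop considering it.

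*Stage 0.* If $(f)$ carries $\ell$, assign it this system. For the other lines, apply Lemma 9 with the empty system and $h=f$.

*Stage 1.* Each remaining line is carried by a system $\Phi$ of length one. Since $f,g$ are coprime, one of them is not identically zero on $V_{\Phi,\ell}$. Apply Lemma 9 with that polynomial as $h$.

*Stage 2.* Each remaining line is carried by a system $\Phi=(f_1,f_2)$. If $\Phi$ controls it, put it in $\mathcal L_1$. Otherwise $Xf_1,Xf_2,\Delta$ all vanish on its lift. If all three vanish on $V_{\Phi,\ell}$, put the line in $\mathcal L_2$. If not, apply Lemma 9 with one that does not. A line that receives a system of length three is controlled, and goes in $\mathcal L_1$.

At stage $q$ there are at most $A_q$ distinct applications of Lemma 9, all with polynomials in $R_{A_qd}$. The integer $A_q$ depends only on the values of $\varepsilon$ used at earlier stages. At stage $q$, use the lemma with $A_qd$ in place of $d$ and with
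$$\varepsilon=\frac{\kappa}{3A_q^6},\qquad\kappa=\tfrac12\,40^{-5}.$$
Altogether there are $O(1)$ systems, all of weighted degree $O(d)$. Lemmas 7 and 8 give assertions 1 and 2.

By Lemma 9(b), the union $S^*$ of all the exceptional sets satisfies $H_{S^*}(d)\le\kappa r^3d^5$. By (1), this is less than $\dim R_{d/8}$. So some nonzero $f^*\in R_{d/8}$ vanishes on $S^*$, and hence on the lifts of $\mathcal L_3$.

Lines carried by $(f)$ have $f_1=f$ throughout. Let $S'$ be the union of the exceptional sets from applications with $f_1=f$. For each irreducible factor $\varphi$ of $f$, Lemma 9(c) and (1) give
$$H_{S'\cap Z(\varphi)}(d)\le\kappa r^3d^4\|\varphi\|<\dim\frac{R_{d/8}}{R_{d/8}\cap(\varphi)}.$$
Hence some $G_\varphi\in R_{d/8}\setminus(\varphi)$ vanishes on $S'\cap Z(\varphi)$. Lemma 5 now supplies $g^*$. ∎

**Lemma 11.** If coprime $f,g\in K[t,x]$ of degree at most $r$ vanish on all lines of $\mathcal L$, then $I(P,\mathcal L)\le m+2r|\mathcal L|$.

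*Proof.* A general plane $t=\tau$ meets $Z(f,g)$ in a finite set and meets the lines in distinct points. A zero-dimensional complete intersection of plane curves of degrees $a,b$ imposes independent conditions on forms of degree at least $a+b-2$. So there are polynomials $Q_\ell(x)$ of degree at most $2r$ for which the matrix $(Q_\ell|_{\ell'})$, with entries in $K[t]$, is the identity at $t=\tau$.

This matrix is nonsingular. Hence the $n|\mathcal L|$ functions $t^iQ_\ell$, with $0\le i<n$, are linearly independent on the union of the lines. Each gives a tuple of polynomials of degree less than $n+2r$, one for each line, which agree at the points of $P$.

Let $k_z$ be the number of lines through $z$. For $n\ge m$, agreement imposes $\sum_{z\in P}(k_z-1)_+$ independent conditions. Therefore
$$n|\mathcal L|\le(n+2r)|\mathcal L|-\sum_{z\in P}(k_z-1)_+,$$
which proves the lemma. ∎

**Proof of Proposition 4.** Put the lines with at most $Ar+1$ points of $P$ in $\mathcal L'$. By Lemma 6, the other lifts lie in $Z(f,g)$, where $f,g\in R_d$ are coprime, $f$ is squarefree, and $d\ll s$ is a power of $4$.

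Apply Lemma 10, and replace $f^*$ by its squarefree part. Each irreducible factor of $f^*$ divides $g+\lambda f$ for at most one $\lambda\in K$. So we can choose $g+\lambda f$ coprime to $f^*$.

Apply Lemma 10 again, to $\mathcal L_3$ and the pair $(f^*,g+\lambda f)$, with the same $d$. The lifts that now remain lie in the zero set of $f^*$ and of a polynomial coprime to $f^*$ of weighted degree at most $d/8+\|f^*\|\le d/4$.

We have thus replaced $d$ by $d/4$. Repeat until no lines remain or $d=1/4$. In the latter case the equations do not involve $v$, and Lemma 11 applies to the remaining lines.

Put all the families $\mathcal L_2$ in $\mathcal L''$ and all other lines in $\mathcal L'$. Each line is removed only once, and the sum of $d^2$ over the steps is $O(s^2)$. Both required bounds follow. ∎

**Proof of Theorem 3.** We may take $K$ algebraically closed, since a plane containing two of the lines is defined over the original field. We may assume $m,L\ge1$. We may also assume that $p$ is large, since $I(P,\mathcal L)\le mL$.

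Let $C$ be a large constant, and suppose first that $m\le C^{-3/2}p^3$. Put $\rho=\lceil m^{1/3}\rceil$, so that $\rho\ge Cm/p^2$. For integers $r$ with $Cm/p^2\le r\le\rho$, we have
$$s\le4(m/r^3)^{1/2},\qquad rs\le4p/\sqrt C.$$
So Proposition 4 applies for all these $r$.

Let $L(r)$ be the number of lines with at least $2C_0r$ points of $P$. Applying the proposition to these lines gives
$$L(r)\ll m^2/r^4+\sqrt L\,m/r^2.$$
Put $r_0=\lceil m^{1/2}L^{-1/4}+Cm/p^2\rceil$. Then $rL(r)\ll r_0^2L/r$ for $r_0\le r\le\rho$.

By dyadic summation, the lines with fewer than $2C_0\rho$ points contribute $O(r_0L)$ incidences. The family $\mathcal L_0$ of the other lines satisfies $\rho|\mathcal L_0|\ll r_0L$. Both statements are trivial if $r_0>\rho$.

Apply Proposition 4 to $\mathcal L_0$ with $r=\rho$ and $s=1$. The part $\mathcal L'$ contributes $O(r_0L+m)$ incidences. The part $\mathcal L''$ lies in $O(\rho)$ planes. Assign each of its lines to one of these planes containing it. Discard an incidence $(z,\ell)$ if $z$ lies on one of the planes that does not contain $\ell$. This discards $O(\rho|\mathcal L_0|)$ incidences.

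If $(z,\ell)$ and $(z,\ell')$ both survive, then $\ell'$ lies in the plane assigned to $\ell$. So the numbers $k_z$ of surviving incidences satisfy $\sum k_z(k_z-1)\le L^{3/2}$. Cauchy–Schwarz gives $\sum k_z\le m+m^{1/2}L^{3/4}$. Since
$$r_0L\ll m^{1/2}L^{3/4}+mL/p^2+L,$$
the theorem follows in this case.

For larger $m$, split $P$ into $O(m/p^3)$ parts of size at most $C^{-3/2}p^3$. Each contributes $O(p^{3/2}L^{3/4}+p^3+pL)=O(p^3+pL)$ incidences. The total is $O(m+mL/p^2)$. ∎

## 6. Congruence classes

Let $p$ be an odd prime and $G=SO_2(\mathbb F_p)\ltimes\mathbb F_p^2$, so $|G|\asymp p^3$. Put $\nu(g)=|E\cap g^{-1}E|$.

We use the coordinates $a=x_1+ix_2$ and $b=x_1-ix_2$, where $i^2=-1$ in $\overline{\mathbb F}_p$. Elements of $G$ act by
$$(a,b)\mapsto(\lambda a+\alpha,\ \lambda^{-1}b+\beta).$$
In particular, rotations act freely on nonzero vectors, and $G$ acts freely on nonconstant tuples.

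**Lemma 12.** Suppose $|E|\le N$, and each of $a,b$ takes every value at most $\sqrt N$ times on $E$. For a large absolute constant $C$ and all $k\ge C(1+N^2/p^2)$,
$$|\{g\in G:\nu(g)\ge k\}|\ll N^3/k^2.$$

The hypothesis on $a,b$ is automatic when $p\equiv3\pmod4$, since both are then injective on $\mathbb F_p^2$.

*Proof.* Represent $g$ by the point $(\lambda,\alpha,\lambda\beta)$. It sends $(a,b)$ to $(a',b')$ exactly when this point lies on the line
$$\{(t,\ a'-ta,\ tb'-b)\}.$$
Pairs of points of $E$ give at most $N^2$ lines, all distinct, and $g$ lies on $\nu(g)$ of them.

Such a line lies in the plane $c_1x_1+c_2x_2+c_3t+c_4=0$ exactly when
$$c_1a'-c_2b+c_4=0,\qquad c_2b'-c_1a+c_3=0.$$
If $c_1c_2\ne0$, then $(a,b)$ determines $(a',b')$. If exactly one of $c_1,c_2$ is zero, then $(a,a')$ or $(b,b')$ is fixed. If both are zero, there is no solution. So every plane contains at most $N$ of the lines.

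Let $m$ be the number of motions in question. Apply Theorem 3 with $L=N^2$ and absorb the terms $m$ and $mN^2/p^2$. This gives $km\ll m^{1/2}N^{3/2}+N^2$. We may assume $k\le N$, and the lemma follows. ∎

Let $\Omega\subset(\mathbb F_p^2)^j$ be the union of the $G$-orbits meeting $E^j$. The function $y\mapsto|\{g:gy\in E^j\}|$ is supported on $\Omega$. Its sum is $|G||E|^j$, and the sum of its squares is $|G|\sum_g\nu(g)^j$. Each congruence class has at most $2|G|$ elements. Hence Cauchy–Schwarz gives
$$2|G|\,|T_j(E)|\ge|\Omega|\ge\frac{|G||E|^{2j}}{\sum_g\nu(g)^j}.\tag{5}$$

**Proof of Theorem 1.** The mean of $\nu$ is $\mu=N^2/p^2$, and $1\le\mu\le N$. Let $\hat E$ be the unnormalized Fourier transform of $1_E$. Plancherel's identity in the translation variable gives
$$\sum_g(\nu(g)-\mu)^2=p^{-2}\sum_{\theta\in SO_2}\sum_{\xi\ne0}|\hat E(\xi)|^2|\hat E(\theta^{-1}\xi)|^2\le p^2N^2.$$
The inequality uses the free action of rotations and $\sum_\xi|\hat E(\xi)|^2=p^2N$.

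By Taylor's theorem,
$$\nu^j\le\mu^j+j\mu^{j-1}(\nu-\mu)+C_j\mu^{j-2}(\nu-\mu)^2+\nu^j1_{\{\nu\ge2C\mu\}}.$$
Sum over $G$. The linear term sums to zero. The quadratic term contributes $O(\mu^{j-3}N^4)=O(N^{j+1})$. By Lemma 12, the last term contributes at most a constant times the sum of $N^3k^{j-2}$ over dyadic $k\le N$. This is $O(N^{j+1})$ because $j\ge3$. Thus
$$\sum_g\nu(g)^j\le|G|\frac{N^{2j}}{p^{2j}}+O(N^{j+1}).$$
By (5),
$$|\Omega|\ge\frac{p^{2j}}{1+O(p^{2j-3}/N^{j-1})},$$
and the first assertion follows. Every class missed by $E$ is disjoint from $\Omega$. It consists of nonconstant tuples, so it has at least $|G|$ elements. The number of missed classes is therefore at most $(p^{2j}-|\Omega|)/|G|$, which gives the second assertion. ∎

**Proof of Theorem 2.** Now $a,b$ are coordinates on $\mathbb F_p^2$. Each point of $E$ lies in an $a$-fibre with more than $\sqrt N$ points, or in such a $b$-fibre, or in neither. Replace $E$ by one of these three subsets having at least $N/3$ points. By (5), it suffices to prove
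$$\sum_g\nu(g)^3\ll N^6/p^3+N^4\log p.\tag{6}$$
In the third case this follows from Lemma 12 by dyadic summation. By symmetry, we may therefore assume
$$E=\bigcup_{a\in A}\{a\}\times B_a,\qquad |A|\le\sqrt N,\qquad n_a=|B_a|\ge1.$$

We use the theorem of Lewko [L, Theorem 1]: $m$ points and $n$ lines in $\mathbb F_p^2$ have at most $3(mn)^{2/3}+m+n+mn/p$ incidences.

For $B,B'\subset\mathbb F_p$ and an invertible affine map $\gamma$, put $\iota_{B,B'}(\gamma)=|\gamma B\cap B'|$ and $M=|B||B'|$. Let $e_{B,B'}$ equal $\iota_{B,B'}$ where that is at least $2+2M/p$, and zero elsewhere. Apply Lewko's theorem to $B\times B'$ and the graphs of the maps $\gamma$. Since $\iota_{B,B'}^2\le M$, it shows that $O(M^2/k^3)$ maps have $\iota_{B,B'}\ge k$, whenever $k\ge2+2M/p$. Also $\sum_\gamma\iota_{B,B'}=(p-1)M$. Hence
$$\sum_\gamma e_{B,B'}^3\ll M^2\log p,\qquad 
\sum_\gamma\iota_{B,B'}^3\ll pM+\frac{M^3}p+M^2\log p.\tag{7}$$

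Write $g=(\gamma,\gamma')$ for the actions of $g$ on the two coordinates. With sums over $a\in A\cap\gamma^{-1}A$,
$$\nu(g)\le2\iota_{A,A}(\gamma)+\frac2p\sum_an_an_{\gamma a}+\sum_ae_{B_a,B_{\gamma a}}(\gamma').$$
We bound the sum over $G$ of the cube of each term. Each $\gamma$ occurs for $p$ motions.

The first term contributes $O(p^2|A|^4)=O(p^2N^2)$.

For the second, put $A_n=\{a:n\le n_a<2n\}$ for dyadic $n\le p$. Then $\sum_nn|A_n|\le N$, and so
$$\sum_nn|A_n|^\theta\ll N^\theta p^{1-\theta}\qquad(\theta=\tfrac13,\tfrac23,1).$$
Minkowski's inequality and (7), applied to the pairs $A_n,A_{n'}$, give
$$\sum_\gamma\Bigl(\sum_an_an_{\gamma a}\Bigr)^3\ll p^5N^2+N^6/p+p^2N^4\log p.$$
So the second term contributes $O(p^3N^2+N^6/p^3+N^4\log p)$.

For the third, $\sum_a(n_an_{\gamma a})^{1/2}\le N$. Hölder's inequality therefore gives
$$\Bigl(\sum_ae_{B_a,B_{\gamma a}}(\gamma')\Bigr)^3\le N^2\sum_a\frac{e_{B_a,B_{\gamma a}}(\gamma')^3}{n_an_{\gamma a}}.$$
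For fixed $a,a'$, a motion with $\gamma a=a'$ is determined by $\gamma'$. By (7), the contribution is
$$\ll N^2\sum_{a,a'}n_an_{a'}\log p\le N^4\log p.$$

Since $N^2\ge p^3$, these three bounds prove (6). ∎
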